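\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\tq}{\tilde{q}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tJ}{\widetilde{J}}
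\newcommand{\tR}{\widetilde{R}}
\newcommand{\txi}{\tilde{\xi}}
\newcommand{\rad}{\mathrm{rad}}

\begin{document}
\title[Stability of multi-line solitons for 2D Toda]{Asymptotic stability of parallel multi-line solitons for 2D Toda in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$2$D Toda, multi-line solitons, transverse stability, asymptotic stability}
\subjclass[2020]{Primary 35B35, 37K40; Secondary 35Q51, 47B36}

\begin{abstract}
We prove that every $N$-soliton of the Toda lattice is nonlinearly stable as a solution of the $2$-dimensional Toda lattice ($2$D Toda). The solitons may have any amplitudes and may travel in both directions. The perturbation is an arbitrary element of the energy space, neither small nor localized. The relative energy with respect to modulated $N$-solitons stays below a fixed multiple of the relative energy of the initial perturbation. As $t\to\infty$, the solution resolves in the energy norm into $N$ line solitons with the original amplitudes and a finite energy solution. The crests are displaced by $o(\sqrt t)$, and this bound is optimal.
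\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
This paper concerns the nonlinear stability of line solitons of the $2$-dimensional Toda lattice
\begin{equation}
\label{eq:toda}
(\pd_t^2-\pd_y^2)q_n=e^{q_{n+1}-q_n}-e^{q_n-q_{n-1}}\,,\qquad (n,t,y)\in\Z\times\R^2\,.
\end{equation}
We write
\[
\nabla q_n=q_{n+1}-q_n\,,\quad R=\nabla q\,,\quad p=\pd_tq\,,\quad Dq=(R,p,\pd_yq)\,.
\]
The norm of $\ell^2=\ell^2(\Z)$ and of its powers is $\|\cdot\|$, and $\ell^2L^2=L^2(\R_y;\ell^2)$.

Solutions that do not depend on $y$ solve the $1$-dimensional Toda lattice. For $\lambda=\pm2\cosh\kappa$ with $\kappa>0$, put
\begin{gather*}
c_\lambda=\pm\frac{\sinh\kappa}{\kappa}\,,\qquad \sE(\lambda)=\sinh2\kappa-2\kappa\,,\qquad
Q_\lambda(x)=\log\frac{\cosh\kappa x}{\cosh\kappa(x-1)}\,,\\
\bS_\lambda(x)=\bigl(Q_\lambda(x+1)-Q_\lambda(x),\,-c_\lambda Q_\lambda'(x),\,0\bigr)\,.
\end{gather*}
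Then $q_n=Q_\lambda(n-c_\lambda t)$ is a $1$-line soliton, $Dq_n=\bS_\lambda(n-c_\lambda t)$, and $\sE(\lambda)$ is its energy per unit length.

In one dimension, the stability of solitons and multi-solitons is known (\cite{MP,BHW,KT}). For \eqref{eq:toda}, Mizumachi \cite[Theorem~1.1]{Miz25} proved the linear stability of $1$-line solitons: a solution of the linearized equation that satisfies a secular term condition decays exponentially in an exponentially weighted space moving with the soliton. He proposed this as a step toward nonlinear stability. Yamazaki \cite{Yam} has since proved linear stability, again in weighted spaces, for small line solitary waves of $2$-dimensional FPU lattices. For the KP-II equation, see \cite{MT,Miz15,Pom} for the nonlinear stability of one line soliton under small perturbations, and \cite{Miz24,Miz26} for linear and spectral results on multi-line solitons.

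We will prove nonlinear orbital and asymptotic stability for \eqref{eq:toda}, for any number of parallel line solitons. There is no weight, no secular term condition and no smallness assumption.

We describe $N$-solitons by their spectrum. A \emph{state} is a pair $X=(R,p)\in\ell^2\times\ell^2$ of real sequences. Its energy and its Jacobi matrix are
\begin{gather*}
H(X)=\sum_n\Bigl\{\frac12p_n^2+F(R_n)\Bigr\}\,,\qquad F(x)=e^x-1-x\,,\\
(J(X)\phi)_n=b_n\phi_{n+1}+b_{n-1}\phi_{n-1}-p_n\phi_n\,,\qquad b_n=e^{R_n/2}\,.
\end{gather*}
For a set $\Lambda\subset\R\setminus[-2,2]$ with $N\ge0$ elements, let
\[
\cM_\Lambda=\Bigl\{X\Bigm| \Lambda\subset\sigma(J(X)),\ H(X)=\sum_{\lambda\in\Lambda}\sE(\lambda)\Bigr\}\,.
\]
We recall in Section~\ref{sec:states} that these are the states obtained from $0$ by $N$ Darboux transformations, that is, the classical $N$-soliton states with velocities $c_\lambda$. An \emph{$N$-line soliton} is a solution $Q$ of \eqref{eq:toda} which is independent of $y$ and whose state $S(t)=(\nabla Q,\pd_tQ)$ lies in $\cM_\Lambda$.

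Let $\cC_\Lambda$ be the set of solutions $q$ of \eqref{eq:toda} such that $D(q-Q)\in C(\R;\ell^2L^2)$ for some such $Q$. All initial data with $D(q-Q)(0)\in\ell^2L^2$ give a solution in $\cC_\Lambda$ (Lemma~\ref{lem:wp}), and $\cC_\emptyset$ is the set of finite energy solutions. For $q\in\cC_\Lambda$ we write $X(t,y)=(R,p)$. The energy of $X$ relative to a state $S=(\bar R,\bar p)$ is
\[
H(X|S)=\sum_n\Bigl\{\frac12(p_n-\bar p_n)^2+e^{\bar R_n}F(R_n-\bar R_n)\Bigr\}\,,
\]
and we measure the initial perturbation by
\[
\cE_0=\int_\R\Bigl\{H(X(0,y)|S(0))+\frac12\|\pd_yq(0,y)\|^2\Bigr\}\,dy<\infty\,.
\]
Finally, $d_\Lambda$ denotes the distance to $\cM_\Lambda\times\{0\}$ in $(\ell^2)^3$.

\begin{theorem}
\label{thm:orbital}
There is a constant $K$ depending only on $\Lambda$ such that for every $q\in\cC_\Lambda$ and $t\in\R$,
\begin{equation}
\label{eq:orbital}
\int_\R\Bigl\{\inf_{S\in\cM_\Lambda}H(X(t,y)|S)+\frac12\|\pd_yq(t,y)\|^2\Bigr\}\,dy\le K\cE_0\,.
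\end{equation}
In particular, if $\|D(q-Q)(0)\|_{\ell^2L^2}\le A$, then
\begin{equation}
\label{eq:orbital2}
\sup_{t\in\R}\|d_\Lambda(Dq(t,\cdot))\|_{L^2(\R)}\le K(\Lambda,A)\|D(q-Q)(0)\|_{\ell^2L^2}\,.
\end{equation}
\end{theorem}

\begin{theorem}
\label{thm:asymp}
For every $q\in\cC_\Lambda$ there exist a finite energy solution $q^\rad$ of \eqref{eq:toda} and functions $\gamma_\lambda\in C^1(\R^2)$, $\lambda\in\Lambda$, such that the following hold as $t\to\infty$, for all $M>0$ and $\sigma>1$.
\begin{itemize}
\item[\rm(i)] $\displaystyle\int_{-Mt}^{Mt}\Bigl\|Dq(t,y)-Dq^\rad(t,y)-\sum_{\lambda\in\Lambda}\bS_\lambda(\cdot-\gamma_\lambda(t,y))\Bigr\|^2dy\to0$.
\item[\rm(ii)] The norms of $\pd_t\gamma_\lambda-c_\lambda$ and $\pd_y\gamma_\lambda$ in $L^2\cap L^\infty(-Mt,Mt)$ tend to $0$, and
\[
\sup_{|y|\le Mt}|\gamma_\lambda(t,y)-c_\lambda t|=o(\sqrt t)\,.
\]
\item[\rm(iii)] $\displaystyle\sum_{|n|\ge\sigma t}\int_\R|Dq^\rad_n(t,y)|^2\,dy\to0$.
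\item[\rm(iv)] $\displaystyle\int_\R d_\Lambda\bigl(Dq(t,y)-Dq^\rad(t,y)\bigr)^2\,dy\to0$.
\end{itemize}
\end{theorem}

\begin{remark}
Since $|c_\lambda|>1$, the solitons leave the radiation behind. The perturbation may, for example, erase all the solitons along a segment of any finite length. Each of them then recovers, with exactly its original amplitude.
\end{remark}

\begin{remark}
We do not treat oblique or intersecting line solitons (\cite{BW}), and we do not claim that $q^\rad$ scatters to a solution of the linear equation. Our theorems give no decay rate, so the weighted exponential estimate of \cite{Miz25} is not a formal consequence of them.
\end{remark}

For the equation studied in \cite{Miz25}, Theorem~\ref{thm:orbital} gives a bound that needs neither a weight nor a secular term condition.

\begin{corollary}
\label{cor:linear}
Let $Q_n=Q_\lambda(n-c_\lambda t)$, and let $\xi$ solve the linearization of \eqref{eq:toda} at $Q$ with $D\xi\in C(\R;\ell^2L^2)$. Then
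\[
\sup_{t\in\R}\inf_{a\in L^2(\R)}\|D\xi(t)-a(y)\pd_tDQ(t)\|_{\ell^2L^2}\le K(\lambda)\|D\xi(0)\|_{\ell^2L^2}\,.
\]
\end{corollary}

The bound on the crests cannot be improved, even for one soliton and small data.

\begin{proposition}
\label{prop:sharp}
Let $\Lambda=\{\lambda\}$, and let $\omega(t)>0$ tend to $0$ as $t\to\infty$. There are $q\in\cC_\Lambda$ with arbitrarily small $\cE_0$ such that every $\gamma_\lambda$ as in Theorem~\ref{thm:asymp} satisfies
\[
\limsup_{t\to\infty}\frac{1}{\omega(t)\sqrt t}\sup_{|y|\le4t}|\gamma_\lambda(t,y)-c_\lambda t|=\infty\,.
\]
\end{proposition}

The proof of Theorem~\ref{thm:orbital} is variational. The $N$-soliton states minimize $H$ when $N$ eigenvalues of $J$ are prescribed. This is a consequence of the sum rule of Killip and Simon \cite{KS}, and Schimmer \cite{Sch} proved the corresponding inequality by commutation. Characterizations of this kind give the stability of KdV multi-solitons (\cite{MS,KV}). For \eqref{eq:toda} the eigenvalues of $J(X(t,y))$ are not conserved. We use instead the growth of $m$-dimensional volumes under the equation $2\pd_y\phi=J\phi$, which is conserved. We bound it from above by the eigenvalues at time $t$, and from below by the data at time $0$. The lower bound is a version, for exterior powers, of the averaging inequality for principal eigenvalues (\cite{DV,HSV}).

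For Theorem~\ref{thm:asymp} we remove the solitons one at a time by B\"acklund transformations. Their use in stability problems goes back to \cite{MV,MP,MT}, and \cite{Miz25} uses the linearization of the transformation below. At a fixed time, the transformation is a semi-discrete viscous conservation law in which $y$ is the evolution variable. Relative entropy and $\ell^1$-contraction, two standard tools for such laws, allow us to solve it for large data. We then write the solution as a nonlinear superposition of two solutions with one soliton fewer. This step is a form of double commutation (\cite{GT}), and a related superposition was used for KP-II by Pompili \cite{Pom}.

The paper is arranged as follows. Section~\ref{sec:states} gives a quantitative variational characterization of $\cM_\Lambda$, and Section~\ref{sec:transfer} bounds the resulting functional along the flow. The B\"acklund transformations are constructed in Section~\ref{sec:BT}. Section~\ref{sec:null} treats the case $N=0$, and Section~\ref{sec:fast} contains the induction step. The proofs are completed in Section~\ref{sec:proof}.

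\section{The Lax pair and $N$-soliton states}
\label{sec:states}
Let $\pd_\pm=\pd_t\pm\pd_y$ and $(B\phi)_n=b_n\phi_{n+1}$, so that $J=B+B^*-p$. Put $P=B^*-B-\pd_yq$. Equation \eqref{eq:toda} is the compatibility condition $\pd_tJ-\pd_yP+\frac12[J,P]=0$ of
\begin{equation}
\label{eq:lax}
2\pd_y\phi=J\phi\,,\qquad 2\pd_t\phi=P\phi\,.
\end{equation}
If $q$ is independent of $y$, then $P$ is skew-symmetric. In that case $H$ and $\sigma(J)$ are conserved, $\cM_\Lambda$ is invariant, and normalized eigenvectors of $J$ can be chosen to solve $2\pd_t\phi=P\phi$.

The essential spectrum of $J(X)$ is $[-2,2]$, and the eigenvalues outside it are simple. The \emph{reflection} $q_n\mapsto-q_{-n}$ preserves \eqref{eq:toda} and $H$, and replaces $J$ by an operator unitarily equivalent to $-J$. It maps $\cC_\Lambda$ to $\cC_{-\Lambda}$, and $Q_\lambda(n-\gamma)$ to $Q_{-\lambda}(n+1+\gamma)$.

We first recall the commutation method (\cite{GT,Sch}).

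\begin{lemma}
\label{lem:comm}
Let $\lambda=2\cosh\kappa>2$. Let $u$, $v$ be positive sequences such that $v_n\to v_{\pm\infty}\in\{e^\kappa,e^{-\kappa}\}$ and $u_n\to1/v_{\pm\infty}$ as $n\to\pm\infty$. Define $X$ and $\tX$ by
\begin{equation}
\label{eq:comm}
e^{R_n}=u_nv_n\,,\quad p_n=u_n+v_{n-1}-\lambda\,,\quad
e^{\tR_n}=u_{n+1}v_n\,,\quad \tilde p_n=u_n+v_n-\lambda\,.
\end{equation}
If one of them is a state, then so is the other, and $J=J(X)$ and $\tJ=J(\tX)$ are at most $\lambda$. Moreover, the following hold.
\begin{itemize}
\item[\rm(i)] If $v_{\pm\infty}=e^{\pm\kappa}$, then $\lambda\in\sigma(J)$, $\sigma(\tJ)=\sigma(J)\setminus\{\lambda\}$ and $H(X)=H(\tX)+\sE(\lambda)$.
\item[\rm(ii)] If $v_{+\infty}=v_{-\infty}$, then $\sigma(\tJ)=\sigma(J)$ and $H(X)=H(\tX)$.
\end{itemize}
\end{lemma}
\begin{proof}
With $f(v)=\lambda v-v^2/2-\log v$, we have
\[
\tfrac12p_n^2+F(R_n)-\tfrac12\tilde p_n^2-F(\tR_{n-1})=f(v_n)-f(v_{n-1})
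\]
and $f(e^\kappa)-f(e^{-\kappa})=\sE(\lambda)$. This proves the assertions on the energy. Let $(\sA\phi)_n=\sqrt{u_n}\phi_n-\sqrt{v_n}\phi_{n+1}$. Then $\sA^*\sA=\lambda-J$ and $\sA\sA^*=\lambda-\tJ$, so the spectra agree away from $\lambda$. Solving the first order recurrences, we see that $\ker\sA^*=\{0\}$ in both cases, and that $\ker\sA$ is nontrivial in case (i) and trivial in case (ii).
\end{proof}

By Poincar\'e's theorem on recurrences with convergent coefficients, the ratio $\phi_{n+1}/\phi_n$ of a positive solution of $J(X)\phi=\lambda\phi$ tends to $e^\kappa$ or $e^{-\kappa}$ at each end. Thus Lemma~\ref{lem:comm}~(i) can be applied in two ways.

If $\lambda>2$ is the top eigenvalue of $J(X)$ and $\phi>0$ is its eigenvector, we \emph{remove} $\lambda$ by taking
\begin{equation}
\label{eq:uv-phi}
u_n=b_n\phi_{n+1}/\phi_n\,,\qquad v_n=b_n\phi_n/\phi_{n+1}\,.
\end{equation}
If $\tX$ is given and $\lambda>\sup\sigma(\tJ)$, let $\psi^\pm$ be positive solutions of $\tJ\psi=\lambda\psi$ that decay as $n\to\mp\infty$. We \emph{add} $\lambda$ by taking
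\begin{equation}
\label{eq:uv-psi}
v_n=\tilde b_n\psi_{n+1}/\psi_n\,,\qquad u_{n+1}=\tilde b_n\psi_n/\psi_{n+1}\,,\qquad\psi=\psi^++\psi^-\,.
\end{equation}
Every positive solution that grows at both ends has this form. Hence every removal is undone by an addition, for a suitable normalization of $\psi^\pm$.

Repeated removals and reflections give
\begin{equation}
\label{eq:LT}
H(X)\ge\sum_{\mu\in\sigma(J(X)),\ |\mu|>2}\sE(\mu)\,.
\end{equation}
It follows that $\sigma(J(S))=[-2,2]\cup\Lambda$ for $S\in\cM_\Lambda$, and that $\cM_\Lambda$ consists of the states obtained from $0$ by adding the elements of $\Lambda$, the negative ones through the reflection. In particular, $\cM_\Lambda$ is nonempty, and $\cM_{\{\lambda\}}\times\{0\}=\{\bS_\lambda(\cdot-x)\mid x\in\R\}$. Since $H$ is constant on $\cM_\Lambda$, this set is bounded.

\begin{lemma}
\label{lem:lip}
Let $\tX$, $\tX'$ be states and $A$, $\delta>0$. Assume that $\|\tX\|_{\ell^\infty}$, $\|\tX'\|_{\ell^\infty}$, $\lambda$, $\lambda'\le A$, $J(\tX)\le\lambda-\delta$ and $J(\tX')\le\lambda'-\delta$. If $X$ is obtained by adding $\lambda$ to $\tX$, then some $X'$ obtained by adding $\lambda'$ to $\tX'$ satisfies
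\[
\|X-X'\|_{\ell^\infty}\le C(A,\delta)\,d\,,\qquad d=\|\tX-\tX'\|_{\ell^\infty}+|\lambda-\lambda'|\,.
\]
\end{lemma}
\begin{proof}
Let $v^\pm_n=\tilde b_n\psi^\pm_{n+1}/\psi^\pm_n$, and let $\tJ_{>n}$, $\tJ_{<n}$ be the restrictions of $\tJ$ to half lines. Then
\begin{gather*}
v_n^-=\tilde b_n^2(\lambda-\tJ_{>n})^{-1}_{n+1,n+1}\,,\qquad
v_n^+=\lambda+\tilde p_n-\tilde b_{n-1}^2(\lambda-\tJ_{<n})^{-1}_{n-1,n-1}\,,\\
v_n^+-v_n^-=1/(\lambda-\tJ)^{-1}_{n,n}\ge\delta\,.
\end{gather*}
So $v^\pm$ are bounded above and below, and by the resolvent identity they differ from their primed versions by $O(d)$. The sequence $\theta=\log(\psi^+/\psi^-)$ has increments $\log(v_n^+/v_n^-)\in[C^{-1},C]$. Choose $n_0$ with $|\theta_{n_0}|\le C$, and normalize the primed solutions by $\theta'_{n_0}=\theta_{n_0}$. Then $|\theta_n-\theta_n'|\le Cd|n-n_0|$, and every number between $\theta_n$ and $\theta_n'$ has modulus at least $|n-n_0|/C-C$. Since
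\[
v_n=\frac{e^{\theta_n}v_n^++v_n^-}{e^{\theta_n}+1}\,,
\]
we get $\|v-v'\|_{\ell^\infty}\le Cd$. Now use \eqref{eq:comm}.
\end{proof}

Label the elements of $\Lambda$ as $\lambda_1>\dots>\lambda_{N_+}>2$ and $\lambda_{-1}<\dots<\lambda_{-N_-}<-2$. Label the eigenvalues $\mu_j(X)$ of $J(X)$ in the same way, with $\mu_{\pm j}=\pm2$ if there are fewer than $j$ eigenvalues on that side. Extended by $0$ to $[-2,2]$, the function $\sE$ is convex, and $\sE'(\lambda)=\sqrt{\lambda^2-4}$ for $\lambda\ge2$. Define
\[
\cF_\Lambda(X)=H(X)-\sum_j\sT_j(\mu_j(X))\,,\qquad \sT_j(\mu)=\sE(\lambda_j)+\sE'(\lambda_j)(\mu-\lambda_j)\,,
\]
where $j$ runs over the labels of $\Lambda$. This function is continuous, and \eqref{eq:LT} gives
\begin{equation}
\label{eq:F-eig}
\cF_\Lambda(X)\ge\sum_j\{\sE(\mu_j)-\sT_j(\mu_j)\}\ge C^{-1}\sum_j\min\{1,|\mu_j-\lambda_j|^2\}\,.
\end{equation}
Since $\|J(X)\|\le C(1+H(X)^{1/2})$, we also have
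\begin{equation}
\label{eq:H-F}
H(X)\le2\cF_\Lambda(X)+C\,.
\end{equation}
Every $S\in\cM_\Lambda$ is a zero, hence a minimum point, of $\cF_\Lambda$. Therefore
\begin{equation}
\label{eq:EL}
dH(S)=\sum_j\sE'(\lambda_j)\,d\mu_j(S)\,.
\end{equation}
The right-hand side is quadratic in the eigenvectors, which decay exponentially. So each $S\in\cM_\Lambda$ decays exponentially as $n\to\pm\infty$.

\begin{proposition}
\label{prop:coercive}
There is a constant $C$ depending only on $\Lambda$ such that for every state $X$,
\[
\inf_{S\in\cM_\Lambda}H(X|S)\le C\cF_\Lambda(X)\,.
\]
\end{proposition}
\begin{proof}
We first show by induction on $N$ that, if $\cF_\Lambda(X)$ is small enough, then
\begin{equation}
\label{eq:sup-close}
\|X-S\|_{\ell^\infty}^2\le C\cF_\Lambda(X)\quad\text{for some $S\in\cM_\Lambda$.}
\end{equation}
This is clear for $N=0$. For $N\ge1$ we may assume $N_+\ge1$. By \eqref{eq:F-eig}, $|\mu_1-\lambda_1|^2\le C\cF_\Lambda(X)$. Remove $\mu_1$ from $X$ to get $\tX$, and let $\Lambda'=\Lambda\setminus\{\lambda_1\}$. By Lemma~\ref{lem:comm},
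\[
\cF_{\Lambda'}(\tX)=\cF_\Lambda(X)-\{\sE(\mu_1)-\sT_1(\mu_1)\}\le\cF_\Lambda(X)\,.
\]
So $\|\tX-\widetilde S\|_{\ell^\infty}^2\le C\cF_\Lambda(X)$ for some $\widetilde S\in\cM_{\Lambda'}$. The gap between $\sigma(J(\widetilde S))$ and $\lambda_1$ depends only on $\Lambda$. Hence Lemma~\ref{lem:lip} applies to $(\tX,\mu_1)$ and $(\widetilde S,\lambda_1)$, and gives \eqref{eq:sup-close}.

Since $H(X|S)=H(X)-H(S)-dH(S)(X-S)$, it follows from \eqref{eq:EL} that
\[
H(X|S)=\cF_\Lambda(X)+\sum_j\sE'(\lambda_j)\{\mu_j(X)-\lambda_j-d\mu_j(S)(X-S)\}\,.
\]
By second order perturbation theory, the sum is $O(\|X-S\|_{\ell^\infty}^2)$. The constant is uniform because $\cM_\Lambda$ is bounded and isospectral. This proves the proposition when $\cF_\Lambda(X)$ is small.

In the remaining case, fix any $S\in\cM_\Lambda$. Since $S$ is summable and $\|X\|_{\ell^\infty}\le C(1+H(X))$, we have $H(X|S)\le C(1+H(X))$. We conclude by \eqref{eq:H-F}.
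\end{proof}

\section{Growth of the transfer matrix}
\label{sec:transfer}
In this section we bound $\cF_\Lambda$ along solutions of \eqref{eq:toda}. The energy density $e_n=\frac12p_n^2+\frac12(\pd_yq_n)^2+F(R_n)$ satisfies
\begin{equation}
\label{eq:local-energy}
\pd_te_n=\pd_y(p_n\pd_yq_n)+I_n-I_{n-1}\,,\qquad I_n=p_{n+1}(e^{R_n}-1)\,.
\end{equation}

\begin{proposition}
\label{prop:EC}
For every $q\in\cC_\Lambda$ and $t\in\R$,
\[
\int_\R\Bigl\{\cF_\Lambda(X(t,y))+\frac12\|\pd_yq(t,y)\|^2\Bigr\}\,dy\le\cE_0\,.
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:wp} and Fatou's lemma, we may assume that the initial perturbation is smooth and compactly supported. Fix a bounded time interval containing $0$ and $t$, and choose $Y$ so that $q=Q$ for $|y|\ge Y-1$ during this interval. Integrals in this proof are over $[-Y,Y]$.

Let $U(t)$ be the propagator of $2\pd_y\phi=J(X(t,y))\phi$ from $-Y$ to $Y$. The compatibility of \eqref{eq:lax} gives $2\pd_tU=\bar PU-U\bar P$, where $\bar P$ is the skew-symmetric operator associated with $Q$. Let $\phi_j(t)$ be normalized eigenvectors of $J(S(t))$ for $\lambda_j$, with $2\pd_t\phi_j=\bar P\phi_j$. The vectors $U\phi_j$ solve the same equation. Hence for $1\le m\le N_+$,
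\[
\mathcal V_m=2\log\|U\phi_1\wedge\dots\wedge U\phi_m\|
\]
does not depend on $t$.

A wedge product $\Psi$ of $m$ solutions of $2\pd_y\phi=J\phi$ solves $2\pd_y\Psi=J^{(m)}\Psi$, where $J^{(m)}$ is the sum of the actions of $J$ on the $m$ factors. Since $J^{(m)}\le\mu_1+\dots+\mu_m$ on $\bigwedge^m\ell^2$,
\begin{equation}
\label{eq:upper}
\mathcal V_m\le\int\sum_{j=1}^m\mu_j(X(t,y))\,dy\,.
\end{equation}

Next we bound $\mathcal V_m$ from below at time $0$. Write $S=S(0)$ and $\Phi=\phi_1(0)\wedge\dots\wedge\phi_m(0)$. In the basis $\delta_{n_1}\wedge\dots\wedge\delta_{n_m}$, $n_1<\dots<n_m$, each nonzero off-diagonal entry of $J^{(m)}$ is one of the $b_n$, because a move to a vacant neighboring site preserves the order of the indices. These moves connect all basis vectors. The vector $\Phi$ is an eigenvector for the top of the spectrum of $J(S)^{(m)}$. By the Perron--Frobenius theorem, we may take all its entries to be positive.

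It follows that the function
\[
X\longmapsto\la\Phi,J(X)^{(m)}\Phi\ra=\sum_{j=1}^m\la\phi_j(0),J(X)\phi_j(0)\ra
\]
is convex, being the sum of a linear function of $p$ and a nonnegative combination of the $e^{R_n/2}$. At $X=S$ it has the same value and derivative as $\mu_1+\dots+\mu_m$. By Lemma~\ref{lem:average},
\begin{equation}
\label{eq:lower}
\mathcal V_m\ge\int\la\Phi,J(X(0,y))^{(m)}\Phi\ra\,dy\ge\int\sum_{j=1}^m\{\lambda_j+d\mu_j(S)(X(0,y)-S)\}\,dy\,.
\end{equation}

Combine \eqref{eq:upper} and \eqref{eq:lower}, multiply by $\sE'(\lambda_m)-\sE'(\lambda_{m+1})>0$, where $\lambda_{N_++1}=2$, and sum over $m$. Do the same for the negative labels, using the reflection. In view of \eqref{eq:EL}, the result is
\[
\int\sum_j\sT_j(\mu_j(X(t,y)))\,dy\ge\int\{H(S)+dH(S)(X(0,y)-S)\}\,dy\,.
\]
By \eqref{eq:local-energy}, the integral $\int\{H(X)+\frac12\|\pd_yq\|^2\}\,dy$ has the same value at times $t$ and $0$. Subtracting the last inequality from this identity proves the proposition.
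\end{proof}

By Proposition~\ref{prop:EC} and \eqref{eq:H-F}, the energy in any strip $y_0\le y\le y_0+1$ is uniformly bounded. This controls both $\int F(R_n)\,dy$ and $\int|\pd_yR_n|^2dy$ on the strip. Hence
\begin{equation}
\label{eq:uniform}
\sup_{n,t,y}|R_n(t,y)|+\sup_{t,y_0}\int_{y_0}^{y_0+1}\|Dq(t,y)\|^2\,dy\le C\,,
\end{equation}
where $C$ depends only on $\Lambda$ and an upper bound for $\cE_0$. In particular, $e_n$ is comparable to $|Dq_n|^2$.

\section{B\"acklund transformations}
\label{sec:BT}
Given $q$ and $\tq$, let $u_n=e^{\tq_n-q_n}$ and $v_n=e^{q_{n+1}-\tq_n}$. We call $(q,\tq)$ a \emph{B\"acklund pair} if
\begin{equation}
\label{eq:BT}
\pd_+\log u_n=v_n-v_{n-1}\,,\qquad \pd_-\log v_n=u_{n+1}-u_n
\end{equation}
(see \cite{Hir,Miz25}). Applying $\pd_-$ to the first equation, we see that if one member of a pair solves \eqref{eq:toda}, then so does the other. At a fixed time, \eqref{eq:BT} is a relation between Cauchy data.

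We compare $(q,\tq)$ with a reference pair $(Q,\tQ)$ that is independent of $y$ and whose sequences $\bar u$, $\bar v$ are bounded above and below. Let
\begin{gather*}
\xi=q-Q\,,\quad\txi=\tq-\tQ\,,\quad k_n=\log\frac{u_n}{\bar u_n}=\txi_n-\xi_n\,,\quad g_n=\log\frac{v_n}{\bar v_n}=\xi_{n+1}-\txi_n\,,\\
z=u-\bar u\,,\qquad w=v-\bar v\,,\qquad \eta_n=\bar u_nF(k_n)+\bar v_nF(g_n)\,,\\
\fe=\sum_n\Bigl\{\frac14(\pd_+\xi_n)^2+\frac14(\pd_-\xi_n)^2+e^{\nabla Q_n}F(\nabla\xi_n)\Bigr\}\,,
\end{gather*}
and define $\tilde\fe$ in the same way from $\txi$ and $\tQ$. Then
\begin{gather}
\label{eq:BT-rel}
\pd_+k_n=w_n-w_{n-1}\,,\qquad\pd_-g_n=z_{n+1}-z_n\,,\\
\label{eq:wz}
\begin{aligned}
w_nz_n&=e^{\nabla Q_n}\{F(\nabla\xi_n)-F(g_n)-F(k_n)\}\,,\\
w_nz_{n+1}&=e^{\nabla\tQ_n}\{F(\nabla\txi_n)-F(g_n)-F(k_{n+1})\}\,.
\end{aligned}
\end{gather}

\begin{lemma}
\label{lem:entropy}
Suppose that \eqref{eq:BT} holds at a given time. Then at that time
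\begin{equation}
\label{eq:entropy-loc}
\begin{split}
2\pd_y\eta_n={}&\tfrac12\{(\pd_+\xi_n)^2+(\pd_-\xi_n)^2-(\pd_+\txi_n)^2-(\pd_-\txi_{n-1})^2\}\\
&+2w_nz_n-w_nz_{n+1}-w_{n-1}z_n+\Theta_{n-1}-\Theta_n\,,
\end{split}
\end{equation}
where $\Theta_n=\frac12(w_n^2-z_n^2)-w_n\pd_+\xi_{n+1}+z_n\pd_-\txi_n$. If $g$ and $k$ are continuous $\ell^2$-valued functions on a $y$-interval and one of $D\xi$, $D\txi$ is in $L^2_{loc}(\ell^2)$ there, then so is the other, and
\begin{equation}
\label{eq:entropy}
\begin{split}
\frac{d}{dy}\sum_n\eta_n={}&\fe-\tilde\fe-\sum_n(e^{\nabla Q_n}-e^{\nabla\tQ_n})F(g_n)\\
&-\sum_n(e^{\nabla Q_n}-e^{\nabla\tQ_{n-1}})F(k_n)\,.
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Since $2\pd_y=\pd_+-\pd_-$, it follows from \eqref{eq:BT-rel} that
\[
2\pd_y\eta_n=w_n\pd_+g_n-z_n\pd_-k_n+2w_nz_n-w_nz_{n+1}-w_{n-1}z_n\,.
\]
Writing \eqref{eq:BT-rel} as $\pd_+\txi_n=\pd_+\xi_n+w_n-w_{n-1}$ and $\pd_-\xi_n=\pd_-\txi_{n-1}+z_n-z_{n-1}$, we find
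\begin{align*}
w_n\pd_+g_n&=\tfrac12(\pd_+\xi_n)^2-\tfrac12(\pd_+\txi_n)^2+\bigl[w_m\pd_+\xi_{m+1}-\tfrac12w_m^2\bigr]_{m=n-1}^{m=n}\,,\\
-z_n\pd_-k_n&=\tfrac12(\pd_-\xi_n)^2-\tfrac12(\pd_-\txi_{n-1})^2-\bigl[z_m\pd_-\txi_m-\tfrac12z_m^2\bigr]_{m=n-1}^{m=n}\,.
\end{align*}
This proves \eqref{eq:entropy-loc}. The same two relations, with $\nabla\xi_n=g_n+k_n$ and $\nabla\txi_n=g_n+k_{n+1}$, give the assertion on $D\xi$ and $D\txi$. Summing \eqref{eq:entropy-loc} and using \eqref{eq:wz}, we obtain \eqref{eq:entropy}.
\end{proof}

Now let $q\in\cC_\Lambda$ be a perturbation of $Q$. We use two reference pairs.
\begin{itemize}
\item[(a)] If $N_+\ge1$, let $\lambda=\lambda_1=2\cosh\kappa$ and $\Lambda'=\Lambda\setminus\{\lambda\}$. Let $\bar\phi(t)>0$ be the normalized eigenvector of $J(S(t))$ for $\lambda$. Define $\bar u$, $\bar v$ by \eqref{eq:uv-phi}, and put $\tQ=Q+\log\bar u$.
\item[(b)] If $\Lambda=\emptyset$, let $Q=\tQ=0$, $\bar u=\bar v=1$, $\lambda=2$ and $\Lambda'=\emptyset$.
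\end{itemize}
In case (a), $e^{\lambda y/2}\bar\phi$ solves \eqref{eq:lax}, which gives \eqref{eq:BT} for $(Q,\tQ)$. By Lemma~\ref{lem:comm}, the state of $\tQ$ is in $\cM_{\Lambda'}$.

Below, $C_0(\R;\ell^2)$ is the space of continuous functions that tend to $0$ as $|y|\to\infty$.

\begin{proposition}
\label{prop:remove}
In both cases there is $\tq\in\cC_{\Lambda'}$, with $D\txi\in C(\R;\ell^2L^2)$, such that $(q,\tq)$ is a B\"acklund pair and $g$, $k\in C(\R;C_0(\R;\ell^2))$. In case {\rm(a)}, we also have $e^{-\eps|n|}(g,k)\in\ell^2L^2$ at $t=0$ for every $\eps>0$.
\end{proposition}
\begin{proof}
We work at $t=0$ until the last step. Let $r=\nabla\xi\in H^1(\R;\ell^2)\subset C_0(\R;\ell^2)$. Constants may depend on $Q$ and on $\sup|r|$.

\emph{Step 1: reduction to an ODE.} Write $k=r/2+h$ and $g=r/2-h$, and consider
\begin{equation}
\label{eq:h}
2\pd_yh_n=j_{n+1}-j_n\,,\qquad j_n=u_n+v_{n-1}-p_n=\lambda+z_n+w_{n-1}-\pd_t\xi_n\,.
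\end{equation}
This is a locally Lipschitz ODE in $\ell^2$ with a forcing term in $L^2(\R;\ell^2)$. Given a solution, put $\tq=q+\log u$, and define $\pd_t\tq$ by the first equation of \eqref{eq:BT}. Since $2\pd_y\log u_n=\pd_yR_n+j_{n+1}-j_n$,
\[
\pd_-\tq_n=\pd_-q_n+v_n-v_{n-1}-\pd_yR_n-j_{n+1}+j_n=\pd_-q_{n+1}-u_{n+1}+u_n\,.
\]
So the second equation of \eqref{eq:BT} holds as well. Note that
\begin{equation}
\label{eq:eta-h}
\eta_n\simeq F(g_n)+F(k_n)=2e^{r_n/2}(\cosh h_n-1)+2F(r_n/2)\,.
\end{equation}

\emph{Step 2: an a priori estimate.} In case (a), let $\phi$ be the positive unit vector with $\phi_{n+1}/\phi_n=e^{h_n}\bar\phi_{n+1}/\bar\phi_n$, and put
\[
\cK(h)=\sum_n\bar\phi_n^2\log(\bar\phi_n/\phi_n)\ge0\,.
\]
Partial sums of $h$ are $O(|n|^{1/2}\|h\|)$ and $\bar\phi$ decays exponentially. Hence $\cK$ is a smooth function on $\ell^2$, and $\cK(0)=0$. In case (b), put $\cK=0$. We claim that any solution of \eqref{eq:h} on $[y_0,y_1]$ satisfies
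\begin{equation}
\label{eq:apriori}
\sup_{[y_0,y_1]}\|h\|^2+\int_{y_0}^{y_1}\tilde\fe\,dy\le C\mathcal R\,,
\end{equation}
where $\mathcal R=\|h(y_0)\|^2+\cK(h(y_0))+\|r(y_0)\|^2+\int_{y_0}^{y_1}\fe\,dy$. In case (b), this follows at once from \eqref{eq:entropy} and \eqref{eq:eta-h}.

In case (a), we have $j_n=(J\phi)_n/\phi_n$ with $J=J(X(0,y))$, and
\begin{align*}
2\pd_y\cK&=\sum_n(\phi_n^2-\bar\phi_n^2)j_n\\
&=\la\phi,J\phi\ra-\la\bar\phi,J\bar\phi\ra-2\sum_nb_n\bar\phi_n\bar\phi_{n+1}(\cosh h_n-1)\,.
\end{align*}
Because $\lambda$ is the top eigenvalue of $J(S(0))$ and is simple and isolated,
\[
\la\phi,J\phi\ra-\la\bar\phi,J\bar\phi\ra\le C\|J-J(S(0))\|^2\le C\fe\,.
\]
Together with \eqref{eq:eta-h}, this yields
\begin{equation}
\label{eq:one-site}
\int_{y_0}^{y_1}\eta_n\,dy\le C_n\mathcal R\quad\text{for each $n$.}
\end{equation}
To treat large $|n|$, let $d_n=(w_n^2+z_n^2)^{1/2}$ and $\zeta_n=\min\{d_n,d_n^{1/2}\}$. Since $g_n+k_n$ is bounded, $\eta_n\simeq\zeta_n^2$. Indeed, both are comparable to $g_n^2+k_n^2$ on bounded sets, and to $e^{\max\{g_n,k_n\}}$ outside a large bounded set. By \eqref{eq:BT-rel},
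\[
\|\nabla\zeta\|^2\le\|\nabla w\|^2+\|\nabla z\|^2\le C(\fe+\tilde\fe)\,,
\]
and so
\begin{equation}
\label{eq:hardy}
\eta_n\le C\eta_0+C|n|(\fe+\tilde\fe)\,.
\end{equation}
The coefficients in the last two sums of \eqref{eq:entropy} decay exponentially. By \eqref{eq:hardy}, there is $n_0$ such that the terms with $|n|>n_0$ add up to at most $C\eta_0+\frac12(\fe+\tilde\fe)$ in modulus. Integrating \eqref{eq:entropy} and using \eqref{eq:one-site} for $|n|\le n_0$, we get \eqref{eq:apriori}.

\emph{Step 3: a solution on the whole line.} By \eqref{eq:apriori}, the solution with $h(-Y)=0$ exists on $[-Y,\infty)$ and is bounded uniformly in $Y$. By the Arzel\`a--Ascoli theorem, a subsequence converges componentwise and locally uniformly as $Y\to\infty$. The limit solves \eqref{eq:h} on $\R$, so it is locally absolutely continuous in $\ell^2$, and $\|h(y)\|^2\le C\int_{-\infty}^y\fe$. Let $y_0\to-\infty$ in \eqref{eq:apriori} and \eqref{eq:one-site}, and use \eqref{eq:hardy}. We obtain $D\txi\in\ell^2L^2$ and the weighted bound in the statement.

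\emph{Step 4: decay as $y\to+\infty$.} Let $\delta>0$. Take $y_0$ large, and let $h'$ solve \eqref{eq:h} on $[y_0,\infty)$, where $h'(y_0)$ is obtained from $h(y_0)$ by replacing finitely many entries by $0$. By \eqref{eq:apriori} we can arrange that $\sup\|h'\|\le\delta$. The difference $f=h-h'$ solves
\[
2\pd_yf_n=a_{n+1}f_{n+1}-(a_n+a_n')f_n+a'_{n-1}f_{n-1}\,,
\]
where the bounded positive coefficients are given by $u_n-u_n'=a_nf_n$ and $v_n-v_n'=-a_n'f_n$. The off-diagonal entries are nonnegative and the column sums vanish, so $\|f\|_{\ell^1}$ is finite and nonincreasing.

Since $\nabla h_n=\nabla\txi_n-(r_n+r_{n+1})/2$, and likewise for $h'$, we have $\nabla f\in L^2(y_0,\infty;\ell^2)$. The inequalities $\|f\|^2\le\|f\|_{\ell^1}\|f\|_{\ell^\infty}$ and $\|f\|_{\ell^\infty}^2\le2\|f\|\|\nabla f\|$ now give $\liminf_{y\to\infty}\|f\|=0$. As $\delta$ is arbitrary, $\liminf_{y\to\infty}\|h\|=0$. Then \eqref{eq:apriori} shows that $\|h(y)\|\to0$.

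\emph{Step 5: evolution in time.} Let $\tq\in\cC_{\Lambda'}$ be the solution with the data just constructed. Since $D\xi$, $D\txi\in C(\R;\ell^2L^2)$, the functions $k(t)-k(0)$ and $g(t)-g(0)$ are in $C(\R;H^1(\R;\ell^2))$. Hence $g$, $k\in C(\R;C_0(\R;\ell^2))$. Let $A_n$ and $A_n'$ be the differences between the two sides of the first and the second equation in \eqref{eq:BT}. Because $q$ and $\tq$ solve \eqref{eq:toda},
\[
\pd_-A_n=-v_nA'_n+v_{n-1}A'_{n-1}\,,\qquad \pd_+A_n'=-u_{n+1}A_{n+1}+u_nA_n\,.
\]
Both lie in $C(\R;L^2_{loc}(\ell^2))$ and vanish at $t=0$. By Gronwall's inequality on backward cones, they vanish for all $t$.
\end{proof}

Next we split $q$ into two solutions that have one soliton fewer.

\begin{proposition}
\label{prop:split}
In case {\rm(a)}, there are positive functions $\rho_n(t,y)$ with $\sum_n\rho_n=1$ such that $m_n^+=\sum_{i\le n}\rho_i$ and $m_n^-=1-m_n^+$ are $C^1$ and have the following properties.
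\begin{itemize}
\item[\rm(i)] $\pd_-m^+_n=-u_n\rho_n$ and $\pd_+m^+_n=-v_n\rho_{n+1}$.
\item[\rm(ii)] The functions $q_n^\pm=q_n+\log(m_n^\pm/m_{n-1}^\pm)$ belong to $\cC_{\Lambda'}$, and $(q^\pm,\tq)$ are B\"acklund pairs. The associated sequences $u_n^\pm=u_nm^\pm_{n-1}/m_n^\pm$ and $v_n^\pm=v_nm^\pm_{n+1}/m_n^\pm$ satisfy
\begin{equation}
\label{eq:logm}
\pd_-\log m_n^\pm=u_n^\pm-u_n\,,\qquad\pd_+\log m_n^\pm=v_n-v_n^\pm\,.
\end{equation}
\item[\rm(iii)] For each $t$, $\log u^\pm\pm\kappa$ and $\log v^\pm\mp\kappa$ are continuous $\ell^2$-valued functions of $y$ which converge in $\ell^2$ as $|y|\to\infty$.
\end{itemize}
\end{proposition}
\begin{proof}
Apply Proposition~\ref{prop:remove} to $q(t,-y)$, and change $y$ back to $-y$. This gives $u^*=\bar ue^{k^*}$ and $v^*=\bar ve^{g^*}$ with
\[
u_n^*v_n^*=u_nv_n\,,\qquad\pd_-\log u_n^*=v_n^*-v_{n-1}^*\,,\qquad\pd_+\log v_n^*=u_{n+1}^*-u_n^*\,.
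\]
Define $\rho$ by $\sum_n\rho_n=1$ and
\[
\frac{\rho_{n+1}}{\rho_n}=\frac{u_n^*}{v_n}=\frac{u_n}{v_n^*}=\frac{\bar\phi_{n+1}^2}{\bar\phi_n^2}e^{G_n}\,,\qquad G=k^*-g\,.
\]
Recall that $\bar\phi_{n+1}/\bar\phi_n\to e^{\mp\kappa}$ as $n\to\pm\infty$. For $t$ and $\|G\|$ bounded, it follows that
\begin{equation}
\label{eq:rho}
\rho_j\le Ce^{-\kappa|i-j|}\rho_i\quad\text{if $j\le i\le0$ or $0\le i\le j$,}
\end{equation}
and that $\rho\in\ell^1$ is a $C^1$ function of $(t,G)$.

Differentiating $\log(\rho_{n+1}/\rho_n)$, we see that $\pd_-\log\rho_n-v_{n-1}^*+u_n$ and $\pd_+\log\rho_n-v_{n-1}+u_n^*$ do not depend on $n$. Multiplying by $\rho_n$ and summing shows that both vanish. Thus
\[
\pd_-\rho_n=u_{n-1}\rho_{n-1}-u_n\rho_n\,,\qquad\pd_+\rho_n=v_{n-1}\rho_n-v_n\rho_{n+1}\,.
\]
This gives (i) and \eqref{eq:logm}. By \eqref{eq:logm}, $(u^\pm,v^\pm)$ satisfy \eqref{eq:BT}, so $q^\pm$ solve \eqref{eq:toda}.

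For $q=Q$ and $\rho=\bar\phi^2$, the same construction gives pairs $(Q^\pm,\tQ)$ independent of $y$. Their sequences satisfy $\bar v_n^\pm\to e^{\pm\kappa}$ as $|n|\to\infty$, and $\bar u^\pm+\bar v^\pm=\bar u+\bar v$ by \eqref{eq:logm}. So the states of $Q^\pm$ and $\tQ$ are related by \eqref{eq:comm}, and Lemma~\ref{lem:comm}~(ii) shows that the state of $Q^\pm$ is in $\cM_{\Lambda'}$. Since $\bar v^\pm_n-\bar v_{n-1}^\pm=\pd_t(\tQ_n-Q_n^\pm)$, the sequences $\bar v^\pm$ and $\bar u^\pm$ converge exponentially.

Regard $\nu_n^\pm=\log(m_n^\pm/m_{n-1}^\pm)$ as a function of $G$. We have $\pd\nu_n^+/\pd G_i=0$ for $i\ge n$, and
\[
0<\frac{\pd\nu_n^+}{\pd G_i}=\frac{m_i^+\rho_n}{m_n^+m_{n-1}^+}\le Ce^{-\kappa(n-i)}\quad\text{for $i<n$.}
\]
To see the last inequality, bound the fraction by $m_i^+/m_{n-1}^+$ if $n\le0$ and by $Cm_i^+\rho_n$ if $n\ge1$, and use \eqref{eq:rho}. The derivatives of $\nu^-$ are treated symmetrically. Hence, on bounded sets,
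\[
|\nu_n^\pm(G)-\nu_n^\pm(G')|\le C\sum_ie^{-\kappa|n-i|}|G_i-G_i'|\,.
\]
Now
\[
\log\frac{u_n^\pm}{\bar u_n^\pm}=k_n-\nu_n^\pm(G)+\nu_n^\pm(0)\,,\qquad
\log\frac{v_n^\pm}{\bar v_n^\pm}=g_n+\nu_{n+1}^\pm(G)-\nu_{n+1}^\pm(0)\,.
\]
So these functions lie in $C_0(\R;\ell^2)$, with norms locally bounded in $t$, which proves (iii). At $t=0$ they also satisfy the weighted bound of Proposition~\ref{prop:remove}. Integrating \eqref{eq:entropy} for the pairs $(q^\pm,\tq)$ and $(Q^\pm,\tQ)$, we get $D(q^\pm-Q^\pm)(0)\in\ell^2L^2$. By Lemma~\ref{lem:wp}, $q^\pm\in\cC_{\Lambda'}$.
\end{proof}

\section{Finite energy perturbations of the null solution}
\label{sec:null}
In this section we show that a finite energy solution of any size carries no energy faster than sound in the direction of $n$. We use monotonicity formulas in the spirit of \cite{MM}, for \eqref{eq:toda} and for \eqref{eq:BT}. See \cite{KM} for a related use of the Miura transformation for KP-II.

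For $\alpha>0$, let $\chi(x)=(1+e^{-\alpha x})^{-1}$. Then $\chi'(x)\le\alpha e^{\alpha x}$ and
\begin{equation}
\label{eq:chi}
0<\chi(x+1)-\chi(x)\le e^\alpha\min\{\chi'(x),\chi'(x+1)\}\,.
\end{equation}
Since $(e^x-1)^2\le2e^{\max\{x,0\}}F(x)$, the flux in \eqref{eq:local-energy} satisfies
\begin{equation}
\label{eq:flux}
|I_n|\le e^{\max\{R_n,0\}/2}\bigl\{\tfrac12p_{n+1}^2+F(R_n)\bigr\}\,.
\end{equation}
We begin with a rough bound, which also holds in the presence of solitons.

\begin{lemma}
\label{lem:rough}
For $q\in\cC_\Lambda$ there is $s_0>0$ such that for every $\eps\in(0,1]$,
\[
\lim_{t\to\infty}\int_\R\sum_{n\ge s_0t+\eps|y|}e_n(t,y)\,dy=0\,.
\]
\end{lemma}
\begin{proof}
Take $\alpha=1$ and $s=1+e^{1+\sup|R|/2}$. The quantity
\[
\sum_n\int_\R\chi(n-T-st-\eps|y|)\,e_n(t,y)\,dy
\]
is finite, because $DQ$ decays exponentially in $n$. It is nonincreasing in $t$ by \eqref{eq:local-energy}, \eqref{eq:chi} and \eqref{eq:flux}. At $t=0$ it tends to $0$ as $T\to\infty$. Take $t=T$ and $s_0=s+1$.
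\end{proof}

\begin{proposition}
\label{prop:null}
If $q\in\cC_\emptyset$ and $\sigma>1$, then $\sum_{|n|\ge\sigma t}\int_\R e_n(t,y)\,dy\to0$ as $t\to\infty$.
\end{proposition}
\begin{proof}
By the reflection, it is enough to consider $n\ge\sigma t$. Fix $1<\sigma_0<\sigma_1<\sigma$ and $\alpha$, $\delta>0$ with $e^{\alpha+\delta/2}\le\sigma_0$. We call $(t,n)\in[0,\infty)\times\Z$ a \emph{large point} if $\sup_yR_n(t,y)\ge\delta$, and we call $n-\sigma_1t$ its \emph{lead}. Since $R\in C(\R;H^1(\R;\ell^2))$, the large points with $t\le T$ form a compact set. We will show that their leads are at most $o(T)$.

The energy is conserved and bounds $\|\pd_yR_n\|_{L^2}$. So at a large point, $R_n\ge\delta/2$ on a $y$-interval of a fixed length, on which $\int e_n\,dy\ge c_0>0$. The energy in $|y|\ge t+L$ is nonincreasing in $t$. Hence this interval lies in $|y|\le t+L_1$ for a fixed $L_1$.

\emph{Step 1.} Suppose that $Z\ge0$ and that all large points with $t<T$ have lead at most $Z$. For $L\ge0$, differentiate $\sum_n\int\chi(n-x(t))e_n\,dy$, where
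\[
x(t)=\sigma_1T+Z+L-\sigma_0(T-t)\,.
\]
By \eqref{eq:chi} and \eqref{eq:flux}, the fluxes at points that are not large are absorbed by the term $-\sigma_0\sum_n\int\chi'e_n\,dy$. At a large point, $n-x(t)\le-L-(\sigma_1-\sigma_0)(T-t)$. So the derivative is at most $Ce^{-\alpha L-\alpha(\sigma_1-\sigma_0)(T-t)}$. Since $x(0)\ge L$,
\begin{equation}
\label{eq:ahead}
\sum_{n\ge\sigma_1T+Z+L}\int_\R e_n(T)\,dy\le2\sum_n\int_\R\chi(n-L)e_n(0)\,dy+Ce^{-\alpha L}\,.
\end{equation}
The right-hand side does not depend on $T$ or $Z$, and it tends to $0$ as $L\to\infty$. Fix $L_0$ for which it is less than $c_0$. Then every large point at time $T$ has lead less than $Z+L_0$.

\emph{Step 2.} Put $Z_0=0$. Given $Z_i$, let $(t_{i+1},n_{i+1})$ be an earliest large point with lead at least $Z_i+1$, if there is one, and let $Z_{i+1}$ be its lead. The times $t_i$ are nondecreasing, and $Z_{i+1}\le Z_i+1+L_0$ by Step~1. Let $m(T)$ be the number of $i\ge1$ with $t_i\le T$. All large points with $t\le T$ then have lead at most
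\[
Z(T)=(L_0+1)m(T)+1\,.
\]

\emph{Step 3.} Take the B\"acklund pair of Proposition~\ref{prop:remove} in case (b), for which $\eta_n=F(g_n)+F(k_n)$. By \eqref{eq:BT-rel} and \eqref{eq:wz},
\[
\pd_-F(g_n)+\pd_+F(k_n)=w_nz_{n+1}-w_{n-1}z_n\,,\qquad -w_nz_{n+1}\le F(g_n)+F(k_{n+1})\,.
\]
The second relation needs no smallness. For $0\le t\le T$, let
\[
W(t,x)=\sum_n\int_{|y|\le3T-t}\chi(n-x)\eta_n(t,y)\,dy\,.
\]
Then $W$ is nonincreasing in $x$. By \eqref{eq:chi} and $e^\alpha<\sigma_1$, the function $W(t,x+\sigma_1t)$ is nonincreasing in $t$.

Since $R_n=g_n+k_n$, we have $\eta_n\ge F(\delta/4)$ wherever $R_n\ge\delta/2$. So for $T\ge L_1$, every large point with $t\le T$ satisfies $W(t,n)-W(t,n+1)\ge c_1$, with $c_1>0$ independent of $T$. If $t_{i+1}\le T$, it follows that
\[
W(t_{i+1},n_{i+1})\le W(t_i,Z_{i+1}+\sigma_1t_i)\le W(t_i,n_i+1)\le W(t_i,n_i)-c_1\,.
\]
Therefore
\[
c_1m(T)\le\int_{|y|\le3T}\sum_n\eta_n(0,y)\,dy=o(T)\,,
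\]
because $g(0)$, $k(0)\in C_0(\R;\ell^2)$. Thus $Z(T)=o(T)$. It remains to apply \eqref{eq:ahead} with $Z=Z(T)$ and $L=(\sigma-\sigma_1)T-Z(T)$.
\end{proof}

\section{Separation of the fastest line soliton}
\label{sec:fast}
The aim of this section is the following induction step.

\begin{proposition}
\label{prop:step}
Let $N_+\ge1$, $\lambda=\lambda_1$ and $\Lambda'=\Lambda\setminus\{\lambda\}$. Assume that {\rm(i)--(iii)} of Theorem~\ref{thm:asymp} hold for $\cC_{\Lambda'}$. Let $q\in\cC_\Lambda$, and let $q^-$ be as in Proposition~\ref{prop:split}. Then there is $\gamma\in C^1(\R^2)$ which has the properties of $\gamma_\lambda$ in Theorem~\ref{thm:asymp}~{\rm(ii)} and satisfies, for every $M>0$,
\[
\lim_{t\to\infty}\int_{-Mt}^{Mt}\|Dq-Dq^--\bS_\lambda(\cdot-\gamma(t,y))\|^2\,dy=0\,.
\]
\end{proposition}

Its proof rests on a trace estimate at a fixed time. Given $\beta>0$, we use the constant reference pair $(0,-\log\beta)$, so that $g=\log(v/\beta)$ and $k=\log(\beta u)$. The energy density of $\tq$ is denoted by $\tilde e_n$.

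\begin{lemma}
\label{lem:trace}
For $\beta\ne1$ there are $\eps_0\in(0,1]$ and $\delta_0$, $C>0$ with the following property. Suppose that \eqref{eq:BT} holds at a given time, that $Dq\in L^2_{loc}(\R;\ell^2)$, and that $g$, $k\in C(\R;\ell^2)$ converge in $\ell^2$ as $|y|\to\infty$. Let $\Gamma_0(y)=x_0+\eps|y|$ with $0<\eps\le\eps_0$, and put
\[
E(y)=\sum_{n\ge\Gamma_0(y)-1}(e_n+\tilde e_n)\,,\qquad A=\int_\R E(y)\,dy\,.
\]
Assume that $A\le\delta_0$ and that $|R_n|$, $|\tR_n|\le\delta_0$ for $n\ge\Gamma_0(y)-1$. Then
\[
\sup_y\sup_{n\ge\Gamma_0(y)+1}\eta_n(y)\le CA\,,\qquad\int_{y_1}^{y_2}\eta_{\lceil\Gamma(y)\rceil}(y)\,dy\le CA
\]
for every function $\Gamma\ge\Gamma_0$ on an interval $[y_1,y_2]$ with Lipschitz constant at most $\eps_0$.
\end{lemma}
\begin{proof}
Let $\cN(x,y)=\int_x^\infty\eta_{\lceil s\rceil}(y)\,ds$, the piecewise linear interpolation of $\sum_{n>l}\eta_n$. For an integer $l\ge\Gamma_0(y)-1$, we sum \eqref{eq:entropy-loc} over $n>l$ and use \eqref{eq:wz} to get
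\[
2\pd_y\cN(l,y)=\Theta_l+F(g_l)-F(k_{l+1})+O(E)\,.
\]
Let $x\ge\Gamma_0(y)$ and $m=\lceil x\rceil$, and suppose that $\cN(x,y)\le\delta_1$, where $\delta_1$ is small. Then $k_{m+1}$ is small. Since $g_n+k_n=R_n$ and $g_n+k_{n+1}=\tR_n$, the numbers $g_{m-1}$, $g_m$, $-k_{m-1}$, $-k_m$, $-k_{m+1}$ are all small, and they differ by $O(E^{1/2})$. Hence
\[
2\pd_y\cN(x,y)=\tfrac12(\beta^2-\beta^{-2})g_m^2+O(|g_m|^3+|g_m|E^{1/2}+E)\,.
\]
Let $\pm$ be the sign of $\beta-1$. For $\delta_1$, $\delta_0$ and $\eps_0$ small, we obtain $\pm\pd_y\cN\ge2\eps_0\eta_m-CE$. As $\pd_x\cN=-\eta_{\lceil x\rceil}$, it follows that
\begin{equation}
\label{eq:along}
\pm\frac{d}{dy}\cN(\Gamma(y),y)\ge\eps_0\eta_{\lceil\Gamma(y)\rceil}-CE(y)
\end{equation}
for almost every $y$ at which $\cN(\Gamma(y),y)\le\delta_1$.

By the assumption on $g$ and $k$, $\cN(\Gamma_0(y),y)\to0$ as $|y|\to\infty$. Integrate \eqref{eq:along} for $\Gamma_0$, starting from $y=\pm\infty$. If $C\delta_0<\delta_1$, a continuity argument gives $\cN(\Gamma_0(y),y)\le CA$ for all $y$. Since $\cN$ is nonincreasing in $x$, the same bound holds for all $x\ge\Gamma_0(y)$. This proves the first estimate, and integrating \eqref{eq:along} over $[y_1,y_2]$ proves the second.
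\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Write $\lambda=2\cosh\kappa$ and $c=c_\lambda$. The sequence $\theta_n=\log(m_n^+/m_n^-)$ increases strictly from $-\infty$ to $\infty$. By Proposition~\ref{prop:split},
\begin{equation}
\label{eq:theta}
\nabla\theta_n=\log(v_n^+/v_n^-)\,,\qquad\pd_-\theta_n=u_n^+-u_n^-\,,\qquad\pd_+\theta_n=v_n^--v_n^+\,.
\end{equation}
With $\Xi(s)=\log(1+e^s)$, we have
\begin{equation}
\label{eq:super}
q_n-q_n^\mp=\Xi(\pm\theta_n)-\Xi(\pm\theta_{n-1})\,.
\end{equation}
Let $\vartheta(t,x,y)$ be the mean over $[x-\frac12,x+\frac12]$ of the piecewise linear interpolation of $\theta$. Then $\vartheta$ is $C^1$ and $\pd_x\vartheta>0$, and this construction reproduces affine sequences. Define $\gamma\in C^1(\R^2)$ by $\vartheta(t,\gamma(t,y),y)=0$.

\emph{Step 1: the energy in a wedge.} Let $\sigma<c$ be larger than $1$ and than all $c_{\lambda'}$, $\lambda'\in\Lambda'$, and let $\eps\in(0,1]$. The energy of each of $\tq$, $q^+$, $q^-$ in the wedge $n\ge\sigma t+\eps|y|$ tends to $0$. Indeed, for $|y|\ge2s_0t/\eps$ this follows from Lemma~\ref{lem:rough} with $\eps/2$ in place of $\eps$, and for $|y|\le2s_0t/\eps$ it follows from the assumption on $\cC_{\Lambda'}$. Since $\sigma$ may be decreased slightly, the same is true on any fixed neighborhood of the wedge. By the Sobolev inequality in $y$, the sequences $\nabla\tq$ and $\nabla q^\pm$ tend to $0$ uniformly there.

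Fix $M$, and choose a small $\eps$ and a number $\sigma'$ with $\sigma+\eps M<\sigma'<c$. Put
\[
a_n=\sum_\pm\bigl(|\log u_n^\pm\pm\kappa|+|\log v_n^\pm\mp\kappa|\bigr)\,.
\]
For large $t$, Lemma~\ref{lem:trace} applies to $(q^\pm,\tq)$ with $\beta=e^{\pm\kappa}$ and $\Gamma_0=\sigma t+\eps|y|$. It gives
\begin{equation}
\label{eq:a-small}
\sup_{|y|\le Mt,\ n\ge\sigma't-5}a_n\to0\,,\qquad\sup_\Gamma\int_{-Mt}^{Mt}a_{\lceil\Gamma(y)\rceil}^2\,dy\to0\,,
\end{equation}
where $\Gamma\ge\sigma't-5$ ranges over the functions with Lipschitz constant at most $\eps_0$.

\emph{Step 2: the crest.} For $|y|\le Mt$ and $n\ge\sigma't-5$, \eqref{eq:theta} shows that
\begin{equation}
\label{eq:Dtheta}
(\nabla\theta_n,\pd_t\theta_n,\pd_y\theta_n)=(2\kappa,-2\kappa c,0)+O(a_n)\,.
\end{equation}
Integrating first along $(t,ct,0)$ and then in $y$, we get $\vartheta(t,ct,y)=o(t)$. Hence $\gamma=ct+o(t)$, uniformly for $|y|\le Mt$. Let
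\[
\Sigma(t,y)=\sum_{i\ge\sigma't-3}e^{-\kappa|i-\gamma|/2}a_i\,.
\]
Implicit differentiation and \eqref{eq:Dtheta} give $|\pd_t\gamma-c|+|\pd_y\gamma|\le C\Sigma$, and $\Sigma\to0$ uniformly for $|y|\le Mt$. So for large $t$ we may use \eqref{eq:a-small} with $\Gamma=\max\{\gamma+l,\sigma't-4\}$ for every $l\in\Z$. Minkowski's inequality then yields
\begin{equation}
\label{eq:Sigma}
\|\Sigma(t)\|_{L^2(-Mt,Mt)}\to0\,.
\end{equation}
This proves the assertions on $\pd_t\gamma$ and $\pd_y\gamma$. By the Cauchy--Schwarz inequality, the mean $\frac1{2M}\int_{-M}^M\{\gamma(t,st)-ct\}\,ds$ has derivative $o(t^{-1/2})$, and $\gamma(t,y)-ct$ differs from this mean by $o(\sqrt t)$. Thus $\gamma=ct+o(\sqrt t)$ for $|y|\le Mt$.

\emph{Step 3: the region $n\ge\sigma't$.} By \eqref{eq:Dtheta}, for $|j-n|\le1$,
\[
|\theta_j-2\kappa(j-\gamma)|\le C\sum_ia_i\,,
\]
where $i$ runs over the integers within distance $3$ of the segment between $n$ and $\gamma$. For large $t$, the right-hand side is at most $\kappa|n-\gamma|+1$. Note that
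\[
\Xi(\pm2\kappa x)-\Xi(\pm2\kappa(x-1))=Q_\lambda(x)\pm\kappa\,,\qquad 0<\Xi(s),\ \Xi'(s),\ \Xi''(s)\le e^s\,.
\]
Use \eqref{eq:super} with the upper signs if $n\le\gamma$ and with the lower signs if $n>\gamma$. With \eqref{eq:Dtheta}, this gives
\[
|D(q-q^\mp)_n-\bS_\lambda(n-\gamma)|\le Ce^{-\kappa|n-\gamma|}\sum_ia_i\le Ce^{-\kappa|n-\gamma|/2}\,\Sigma\,.
\]
By Step~1, both $Dq^+$ and $Dq^-$ tend to $0$ in $\ell^2L^2$ on the set $n\ge\sigma't$, $|y|\le Mt$. By \eqref{eq:Sigma}, so does $Dq-Dq^--\bS_\lambda(\cdot-\gamma)$.

\emph{Step 4: the region $n<\sigma't$.} We first show that $|\log u_n|+|\log v_n|\le C\sqrt t$ for $t\ge1$ and all $n$, $y$. Let $L=\lceil t\rceil$, and let $f(s)$ be the mean of $\log u=\tq-q$ at time $s$ over $\{n,\dots,n+L-1\}\times[y,y+1]$. Then $|f(0)|\le C$. By \eqref{eq:uniform} for $q$ and $\tq$, we have $|f'|\le CL^{-1/2}$ and $|\log u_n(t,y)-f(t)|\le CL^{1/2}$. This bounds $\log u$, and hence $\log v=R-\log u$.

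By Step~2, there is $\delta>0$ such that $\sum_{n\le\sigma't+2}\rho_n\le e^{-\delta t}$ for $|y|\le Mt$ and large $t$. Since $q_n-q_n^-=\log(m_{n-1}^-/m_n^-)$, Proposition~\ref{prop:split}~(i) gives
\[
\sum_{n<\sigma't}|D(q-q^-)_n|\le Ce^{C\sqrt t-\delta t}\,.
\]
The function $\bS_\lambda(\cdot-\gamma)$ is exponentially small in this region as well. Together with Step~3, this proves the proposition.
\end{proof}

\section{Proof of Theorems~\ref{thm:orbital} and \ref{thm:asymp}}
\label{sec:proof}
\begin{proof}[Proof of Theorem~\ref{thm:orbital}]
Propositions~\ref{prop:coercive} and \ref{prop:EC} give \eqref{eq:orbital}. Suppose that $\|D(q-Q)(0)\|_{\ell^2L^2}\le A$. Then $|\nabla(q-Q)(0)|\le CA$ by the Sobolev inequality, so $\cE_0\le C\|D(q-Q)(0)\|_{\ell^2L^2}^2$. By \eqref{eq:uniform} and the boundedness of $\cM_\Lambda$, we have $\|X(t,y)-S\|^2\le CH(X(t,y)|S)$ for $S\in\cM_\Lambda$. These constants depend only on $\Lambda$ and $A$, and \eqref{eq:orbital2} follows.
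\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
We prove (i)--(iii) by induction on $N$. For $N=0$, take $q^\rad=q$ and use Proposition~\ref{prop:null}. For $N\ge1$, the reflection allows us to assume $N_+\ge1$. We take $\gamma_{\lambda_1}$ from Proposition~\ref{prop:step}, and we take $q^\rad$ and the other crests from the induction hypothesis for $q^-\in\cC_{\Lambda'}$.

It remains to prove (iv). For $|y|\le2t$, define a state $X_*$ by $(X_*,0)=\sum_\lambda\bS_\lambda(\cdot-\gamma_\lambda(t,y))$. By (ii), the distances between the crests grow linearly in $t$. So $H(X_*)=\sum_\lambda\sE(\lambda)+O(e^{-\delta t})$ for some $\delta>0$, and the eigenvector of each single soliton solves the eigenvalue equation of $J(X_*)$ up to $O(e^{-\delta t})$. Hence
\[
\pm(\mu_{\pm j}(X_*)-\lambda_{\pm j})\ge-Ce^{-\delta t}\quad\text{for $1\le j\le N_\pm$,}
\]
and $\cF_\Lambda(X_*)\le Ce^{-\delta t}$. By Proposition~\ref{prop:coercive}, $d_\Lambda(X_*,0)^2\le Ce^{-\delta t}$. With (i), this shows that the integral in (iv) over $|y|\le2t$ tends to $0$.

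Now let $0<\eps<1$. By Lemma~\ref{lem:wp}, there are $L$ and $q'\in\cC_\Lambda$ such that $\|D(q'-Q)(0)\|_{\ell^2L^2}\le\eps$ and $q'=q$ for $|y|\ge t+L$, $t\ge0$. By \eqref{eq:orbital2},
\[
\limsup_{t\to\infty}\|d_\Lambda(Dq(t))\|_{L^2(|y|\ge2t)}\le K(\Lambda,1)\eps\,.
\]
So this norm tends to $0$. The same argument with $\Lambda=\emptyset$ shows that $Dq^\rad\to0$ in $L^2(|y|\ge2t;\ell^2)$. This proves (iv).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Apply \eqref{eq:orbital2} to the solution with the Cauchy data of $Q+\eps\xi$. By smooth dependence on the data, for fixed $t$,
\[
\|d_\Lambda(DQ(t)+\eps D\xi(t))\|_{L^2(\R)}\le K\eps\|D\xi(0)\|_{\ell^2L^2}+O(\eps^2)\,.
\]
The set $\cM_{\{\lambda\}}\times\{0\}$ is a smooth embedded curve, with tangent $\pd_tDQ(t)$ at $DQ(t)$. So for almost every $y$, $\eps^{-1}d_\Lambda(DQ+\eps D\xi)$ tends to the distance from $D\xi(t,y)$ to the line $\R\,\pd_tDQ(t)$. Fatou's lemma gives the result.
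\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
We may assume $\lambda>2$. Let $\eps_i=2^{-i}\eps$ with $\eps$ small. Choose $L_i\ge1$ such that $L_{i+1}\ge6L_i$, $\omega(L_i)\le\eps_i/i$ and $\eps_i\sqrt{L_i}\to\infty$. Take cutoff functions $\zeta\in C_c^\infty(1,6)$ and $\zeta_0\in C_c^\infty(-2,2)$ equal to $1$ on $[2,5]$ and on $[-1,1]$, respectively. For $L_i<y<6L_i$, put $\lambda(y)=\lambda+\eps_iL_i^{-1/2}\zeta(y/L_i)$ and
\begin{gather*}
q_n(0,y)=Q_\lambda(n)+\zeta_0(n/L_i^2)\{Q_{\lambda(y)}(n)-Q_\lambda(n)\}\,,\\
\pd_tq_n(0,y)=-c_{\lambda(y)}Q_{\lambda(y)}'(n)\,.
\end{gather*}
For other $y$, take the data of $Q_\lambda(n-c_\lambda t)$. The sequence $\pd_\lambda Q_\lambda$ is bounded, and $\pd_\lambda\bS_\lambda$ decays exponentially. So the $i$-th strip contributes $O(\eps_i^2)$ to $\cE_0$, and $\cE_0=O(\eps^2)$.

Let $\lambda^{(i)}=\lambda+\eps_iL_i^{-1/2}$. In the domain of dependence of $[2L_i,5L_i]$, the solution is independent of $y$, and its data agree with those of $Q_{\lambda^{(i)}}(n-c_{\lambda^{(i)}}t)$ for $|n|\le L_i^2$. Apply Gronwall's inequality to the difference, with the weight $e^{-|n|}$ and the bound \eqref{eq:uniform}. At $t=L_i$ we get
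\[
|Dq_n-\bS_{\lambda^{(i)}}(n-c_{\lambda^{(i)}}t)|\le Ce^{CL_i-L_i^2}\quad\text{for $|n|\le2c_\lambda t$ and $3t\le y\le4t$.}
\]
By Theorem~\ref{thm:asymp}~(i)--(iii), $|\gamma_\lambda(t,y)-c_{\lambda^{(i)}}t|\le C$ for some $y\in[3t,4t]$ when $i$ is large. Since $dc_\lambda/d\lambda>0$,
\[
|\gamma_\lambda(t,y)-c_\lambda t|\ge C^{-1}\eps_i\sqrt t\ge C^{-1}i\,\omega(t)\sqrt t\,.\qedhere
\]
\end{proof}

\appendix
\section{Auxiliary results}
\label{sec:appendix}
We collect the facts on the Cauchy problem that were used above.

\begin{lemma}
\label{lem:wp}
Let $Q$ be an $N$-line soliton, $N\ge0$, and write $q=Q+\xi$. Consider data with $\xi_n(0)\in H^1_{loc}(\R)$ and $D\xi(0)\in\ell^2L^2$.
\begin{itemize}
\item[\rm(i)] Equation \eqref{eq:toda} has a solution with $D\xi\in C(\R;\ell^2L^2)$, and $D\xi(t)$ depends smoothly on $D\xi(0)$.
\item[\rm(ii)] Consider solutions with $q_n\in C(\R;H^1_{loc})\cap C^1(\R;L^2_{loc})$ for which $\sup_n|R_n|$ is locally bounded. Such a solution is determined on $|y-y_0|\le T-|t|$ by its data on $|y-y_0|\le T$.
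\item[\rm(iii)] Smooth data $(\xi,\pd_t\xi)(0)$ with compact support in $\Z\times\R$ are dense for the seminorm $\|D\xi(0)\|_{\ell^2L^2}$. For them, $\xi\in C^\infty(\R^2;\ell^2)$.
\end{itemize}
\end{lemma}
\begin{proof}
With $r=\nabla\xi$, the equation is
\[
(\pd_t^2-\pd_y^2)\xi_n=e^{\nabla Q_n}(e^{r_n}-1)-e^{\nabla Q_{n-1}}(e^{r_{n-1}}-1)\,.
\]
Let $\xi^0$ solve the free wave equation with the same data. Then $\nabla\xi^0\in C(\R;H^1(\R;\ell^2))$. The right-hand side is a smooth function of $r$ in the algebra $H^1(\R;\ell^2)$. So the contraction principle, applied to $\xi-\xi^0$, gives local existence, smooth dependence and persistence of regularity.

The relative energy $\cE(t)=\int\{H(X|S(t))+\frac12\|\pd_yq\|^2\}\,dy$ satisfies
\[
|\cE'(t)|=\Bigl|\sum_n\int\pd_t(e^{\nabla Q_n})F(r_n)\,dy\Bigr|\le C\cE(t)\,.
\]
It controls $\sup|r|$, because $|\int_0^{r_n}F(s)^{1/2}ds|\le\int F(r_n)^{1/2}|\pd_yr_n|\,dy\le C\cE(t)$. So the solution is global.

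Part (ii) follows from d'Alembert's formula and Gronwall's inequality in the supremum norm. For the density in (iii), suppose that $(\nabla\xi,\pd_y\xi)\in\ell^2L^2$ is orthogonal to the gradients of all test functions. This field is free of both curl and divergence, so its Fourier transform vanishes almost everywhere.
\end{proof}

The last lemma is the averaging inequality needed for \eqref{eq:lower}; compare \cite{DV,HSV}.

\begin{lemma}
\label{lem:average}
Let $\mathcal I$ be a countable set, and let $A(y)$, $y_0\le y\le y_1$, be a norm continuous family of bounded symmetric operators on $\ell^2(\mathcal I)$ with nonnegative off-diagonal entries. Let $\Phi$ be a unit vector with positive entries. If $\Psi'=A\Psi$ and $\Psi(y_0)=\Phi$, then
\[
\log\|\Psi(y_1)\|\ge\int_{y_0}^{y_1}\la\Phi,A(y)\Phi\ra\,dy\,.
\]
\end{lemma}
\begin{proof}
For large $C$ all entries of $A+C$ are nonnegative, so $\Psi_i\ge e^{-C(y-y_0)}\Phi_i$. This bound justifies termwise differentiation in
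\[
\frac{d}{dy}\sum_i\Phi_i^2\log\frac{\Psi_i}{\Phi_i}
=\frac12\sum_{i,j}A_{ij}\Bigl(\Phi_i^2\frac{\Psi_j}{\Psi_i}+\Phi_j^2\frac{\Psi_i}{\Psi_j}\Bigr)\ge\la\Phi,A\Phi\ra\,.
\]
The last step is the inequality between the arithmetic and geometric means, with equality for $i=j$. By Jensen's inequality, $\sum_i\Phi_i^2\log(\Psi_i/\Phi_i)\le\log\la\Phi,\Psi\ra\le\log\|\Psi\|$.
\end{proof}

\end{document}
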